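# The Calabi–Yau theorem without a Kähler background

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Hermitian-symplectic manifold with semipositive anticanonical bundle is Kähler. This establishes the Streets–Tian conjecture for such manifolds in every dimension, and in particular whenever $c_1^{BC}=0$. We deduce the generalized Kähler Calabi–Yau conjecture of Apostolov–Fu–Streets–Ustinovskiy in full. As a consequence, every generalized Kähler class with holomorphically trivial canonical bundles contains exactly one structure of constant scalar curvature.

## 1. Introduction

Throughout, $M$ is compact and connected, of complex dimension $n\ge2$.

Apostolov, Streets and Ustinovskiy [ASU] formulate Calabi's problem for generalized Kähler (GK) manifolds: find a structure of constant Goto scalar curvature in a given GK class, and show that it is unique. They obtain obstructions and a conditional uniqueness theorem. Existence results for small Poisson tensors on Kähler manifolds appear in [APS].

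The case corresponding to Yau's theorem is that of *holomorphically trivial canonical bundles*. This means that the two generalized complex structures are defined by global closed pure spinors $\psi_1,\psi_2$. Such a structure is *generalized Calabi–Yau* if
$$\Phi=-\log\frac{(\psi_1,\bar\psi_1)}{(\psi_2,\bar\psi_2)}$$
is constant. Apostolov, Fu, Streets and Ustinovskiy conjectured that every such GK class contains a unique solution, and that the generalized Kähler–Ricci flow converges to it [AFSU, Conjectures 1.1 and 1.2].

**Previous results.** It is proved in [AFSU] that a solution is Kähler and unique, and that the flow converges if a solution exists in the class. Streets [S4] recently proved that pluriclosed flow converges on every Kähler manifold with $c_1=0$. Both existence arguments take a Kähler metric as input. Without one, only special cases were known, such as nondegenerate surfaces [S2] and certain commuting structures of rank one [S1].

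Producing a Kähler metric leads to an older problem. A Hermitian metric is *Hermitian-symplectic* if its fundamental form is the $(1,1)$-part of a closed real $2$-form. The Streets–Tian conjecture [ST1] predicts that a compact manifold with such a metric is Kähler. It is known for surfaces [LZ, ST1], twistor spaces [V], Fujiki's class $\mathcal C$ [Ch], and various homogeneous quotients (see [CC]). To my knowledge it was open for $n\geq3$ even when the canonical bundle is trivial.

**New results.** For a smooth positive volume form $\mu$, write $\operatorname{Ric}(\mu)=-\sqrt{-1}\partial\bar\partial\log\mu$. Let $\rho_B$ denote the Bismut Ricci form.

**Theorem A.** *Let $\omega_0$ be a Hermitian-symplectic metric on $M$, and suppose that $\operatorname{Ric}(\mu)\ge0$. The solution of*
$$\partial_t\omega=-\rho_B^{1,1}+\operatorname{Ric}(\mu),\qquad\omega(0)=\omega_0,$$
*exists for all time. It converges exponentially in $C^\infty$ to a Kähler metric $\omega_\infty$ in the Aeppli class of $\omega_0$, and $\omega_\infty^n/\mu$ is constant.*

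*In particular, the Streets–Tian conjecture holds whenever $-K_M$ is Hermitian semipositive.*

If $c_1^{BC}(M)=0$, we may take $\operatorname{Ric}(\mu)=0$, and the flow is then the ordinary pluriclosed flow.

**Theorem B.** *Let $(g,b,I,J)$ be a GK structure on $M$ with holomorphically trivial canonical bundles. The generalized Kähler–Ricci flow exists for all time and converges exponentially to the unique generalized Calabi–Yau structure in the GK class. In particular, $(M,I)$ is Kähler.*

Theorem B includes the conjecture of Apostolov and Streets [AS, Conjecture 1.2]: every compact nondegenerate GK structure is a Hamiltonian deformation of one whose metric is hyperkähler.

**Corollary C.** *Each GK class in Theorem B contains exactly one structure of constant Goto scalar curvature with respect to its adapted volume form $(\psi_2,\bar\psi_2)$.*

The sign of $\operatorname{Ric}(\mu)$ is used in an essential way. We do not prove the Streets–Tian conjecture without it.

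**Method.** Let $h$ be the initial metric. On a Kähler background, a scalar potential absorbs the bad term in the Schwarz lemma for $\operatorname{tr}_gh$. Here there is no such potential, and Section 4 replaces it with the following argument.

If $\operatorname{tr}_gh$ blows up, the identity map $(M,g)\to(M,h)$ has definite scale-invariant energy on average over many scales. Most of these scales carry an almost holomorphic radial vector field. Now $h$ differs from a late metric $g_s$ by the $(1,1)$-part of an exact form, and we show that $g_s$ has small energy. Integration by parts along the radial field shows that $h$ has no radial energy, and then that it has no energy at all.

The entropy formulas below are complex versions of those of Perelman [P], Oliynyk–Suneeta–Woolgar [OSW] and Streets [S3]. The radial argument is inspired by Ahlfors' lemma and Struwe's monotonicity formula. The maximum principles for forms and the matrix in Lemma 5.1 come from [S1]. For a related use of entropy in the Kähler case, see [CL].

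## 2. Evolution equations

Write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and $h=g_0$. Commas denote partial derivatives. Formulas with repeated lower indices are written at a point where $g_{i\bar j}=\delta_{ij}$. Unmarked norms and traces use $g=g_t$, and norms sum over all indices. Constants $C$ depend only on the initial data and $\mu$.

Let $\nabla$ be the $(1,0)$-part of the Chern connection, with $\Gamma_{ip}^k=g^{k\bar q}g_{p\bar q,i}$. Put
$$T_{ip\bar q}=g_{p\bar q,i}-g_{i\bar q,p},\qquad\vartheta_i=g^{p\bar q}T_{ip\bar q},$$
$$\Delta=g^{p\bar q}\partial_p\partial_{\bar q},\qquad\Box=\partial_t-\Delta,\qquad D=g^{p\bar q}\nabla_p\nabla_{\bar q}.$$
For a $(1,0)$-form $\xi$, let $\bar\partial\xi$ denote the matrix $(\xi_{i,\bar j})$, and let $\xi^\sharp=g^{i\bar j}\bar\xi_j\partial_i$. For a matrix $A=(A_{i\bar j})$, let $A^*$ be its adjoint and $A[v]=A_{i\bar j}v^i\bar v^j$. Finally, set
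$$(T\cdot A)_i=T_{ip\bar k}A_{k\bar p},\qquad(N_\xi)_{k\bar p}=\overline{T_{ip\bar k}}\,\xi_i,$$
so that $\langle T\cdot A,\xi\rangle=\langle A,N_\xi\rangle$.

Define
$$\Psi=\tfrac12\log(\omega^n/\mu),\qquad\sigma=e^{\Psi}\mu,\qquad X=\partial\Psi-\vartheta,\qquad U=\bar\partial X.$$
The flow of Theorem A is
$$\dot g=U+U^*=-S+Q+R.\tag{2.1}$$
Here $R_{i\bar j}=-(\log\mu)_{,i\bar j}\ge0$, and
$$S_{i\bar j}=-g_{i\bar j,p\bar p}+g_{i\bar q,p}\,g_{q\bar j,\bar p},\qquad Q_{i\bar j}=T_{ip\bar q}\overline{T_{jp\bar q}}.$$
The second equality in (2.1) is the standard identity for pluriclosed metrics [ST1]. For a general Hermitian metric, the two sides differ by a trace of $\partial\bar\partial\omega$.

The system $\dot g=-S+Q+R$ is strictly parabolic. Along it, the closed form $\partial\bar\partial\omega$ satisfies a homogeneous linear parabolic equation, so it remains zero. Thus (2.1) has a solution on a maximal interval $[0,t_*)$.

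Choose a closed real form $F_0$ with $F_0^{1,1}=\omega_0$, and evolve it by $\dot F=2\,d\operatorname{Im}X$. Then $F^{1,1}=\omega$ and $[F]$ is constant. Writing $F^{2,0}=-\frac{\sqrt{-1}}2\beta_{ip}dz^i\wedge dz^p$, we have
$$\beta_{ip,\bar q}=T_{ip\bar q},\qquad\partial\beta=0,\qquad\dot\beta_{ip}=X_{p,i}-X_{i,p}.$$

We also use the operator
$$(\mathcal L\xi)_i=g^{p\bar q}\xi_{i,p\bar q}+(\partial_ig^{p\bar q})\xi_{p,\bar q}=(D\xi-T\cdot\bar\partial\xi)_i.$$
If $\partial\xi=0$, then $\mathcal L\xi=\partial\operatorname{tr}\bar\partial\xi$.

**Lemma 2.1.** *Along the flow,*
$$\dot\Psi=\operatorname{tr}U=\Delta\Psi+\tfrac12|T|^2,\qquad\dot\beta=D\beta,$$
$$\dot X=\mathcal LX+T\cdot\dot g=DX+T\cdot U^*.$$

*Proof.* Since $T_{ip\bar p,\bar i}=\beta_{ip,\bar p\bar i}=0$,
$$\operatorname{tr}\bar\partial\vartheta=-\overline{g_{p\bar q,i}}\,T_{ip\bar q}=-\tfrac12|T|^2.\tag{2.2}$$
This gives the first formula.

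Using $\vartheta_i=g^{k\bar q}\beta_{ik,\bar q}$ and $\partial\beta=0$, we find
$$\dot\beta_{ip}=\vartheta_{i,p}-\vartheta_{p,i}=\beta_{ip,k\bar k}-\Gamma_{pq}^kT_{ik\bar q}+\Gamma_{iq}^kT_{pk\bar q}.$$
Subtracting $D\beta$ leaves $-T_{pq\bar k}T_{ik\bar q}+T_{iq\bar k}T_{pk\bar q}=0$.

Finally, $\dot T_{ip\bar q}=X_{p,i\bar q}-X_{i,p\bar q}$, so
$$\dot X_i=\partial_i(g^{p\bar q}X_{p,\bar q})-g^{p\bar q}\dot T_{ip\bar q}+(T\cdot\dot g)_i=(\mathcal LX+T\cdot\dot g)_i.\qquad\square$$

Commuting Chern derivatives gives
$$\Delta|\xi|^2=2\operatorname{Re}\langle D\xi,\xi\rangle+|\nabla\xi|^2+|\bar\partial\xi|^2+S[\xi^\sharp].$$
Since $Q[\xi^\sharp]=|N_\xi|^2$, equation (2.1) yields
$$\Box|\xi|^2=2\operatorname{Re}\langle\dot\xi-D\xi,\xi\rangle-|\nabla\xi|^2-|\bar\partial\xi|^2-|N_\xi|^2-R[\xi^\sharp].\tag{2.3}$$
In particular, if $\dot\xi=\mathcal L\xi+T\cdot A$, then
$$\Box|\xi|^2\le-|\nabla\xi|^2-|\bar\partial\xi+N_\xi|^2+2\operatorname{Re}\langle A,N_\xi\rangle.\tag{2.4}$$
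Applying this to $X$, and the two-index version of (2.3) to $\beta$, gives
$$\Box|X|^2\le-|\nabla X|^2-|U^*-N_X|^2,\qquad\Box|\beta|^2\le-|T|^2.\tag{2.5}$$
We also have $\Box\Psi\ge0$ and $\Box(2\Psi+|\beta|^2)\le0$. By the maximum principle,
$$|\beta|+|\Psi|\le C,\qquad a(t):=\sup_M|X_t|\ \text{ is nonincreasing}.\tag{2.6}$$
Thus $\omega^n$, $\sigma$ and $\mu$ are uniformly comparable.

Let $u=\operatorname{tr}_gh$ and $\Upsilon=\Gamma(h)-\Gamma(g)$. Measure the lower indices of $\Upsilon$ with $g$ and its upper index with $h$. Apply the computation (2.3) to the identity map, viewed as a holomorphic section of $(T^*M,g)\otimes(TM,h)$. The curvature of $h$ contributes at most $Cu^2$, and we obtain the Schwarz inequalities
$$\Box u\le-|\Upsilon|^2+Cu^2,\qquad|\partial u|^2\le u|\Upsilon|^2.\tag{2.7}$$

## 3. Conjugate heat solutions

For a positive volume form $\nu$, put
$$f=\log(\sigma/\nu),\qquad Z=X+\partial f,\qquad Y=Z^\sharp.$$
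Since $Z=\partial\log(\omega^n/\nu)-\vartheta$, in coordinates we have $\partial_{\bar j}(g^{i\bar j}\nu)=-Y^i\nu$. Hence
$$\int\operatorname{tr}\bar\partial\xi\;\nu=\int\xi(Y)\,\nu,\qquad\int\Delta v\;\nu=\int Y(v)\,\nu=\int\bar Y(v)\,\nu.\tag{3.1}$$

Now let $\nu_t$ be probability measures solving $\dot\nu=-\partial_i\partial_{\bar j}(g^{i\bar j}\nu)$. Equivalently, $\frac d{dt}\int v\,\nu=\int\Box v\,\nu$ for every smooth $v$. The *kernel based at* $(x_0,t_0)$ is the solution that tends to $\delta_{x_0}$ as $t\uparrow t_0$. For a kernel we write $\tau=t_0-t$.

Integrate (2.5) and the identity $\Box\Psi^2=\Psi|T|^2-2|\partial\Psi|^2$ against $\nu$. With (2.6), this gives
$$\int_0^{t_0}\!\!\int\big(|T|^2+|\dot g|^2+|X|^2\big)\,\nu\,dt\le C.\tag{3.2}$$
For a kernel, $|X|^2(x_0,t_0)\le\int|X|^2\nu_t$ whenever $t<t_0$. Therefore
$$a(t)^2\le C/t.\tag{3.3}$$

Set
$$P=\bar\partial Z,\qquad N=N_Z,\qquad E=P+N-\dot g.$$

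**Lemma 3.1.** *For every time-dependent $(1,0)$-form $\xi$,*
$$\frac d{dt}\int\xi(Y)\,\nu=\int\Big(\dot\xi(Y)-\bar\partial\xi[Y]+\operatorname{tr}(\bar\partial\xi\,E)\Big)\nu.$$

*Proof.* Put $v=\operatorname{tr}\bar\partial\xi$. By (3.1), the left side equals
$$\int\Box v\,\nu=\int\big(\dot\xi(Y)-\operatorname{tr}(\bar\partial\xi\,\dot g)-\bar Y(v)\big)\nu.$$
Also,
$$\bar Y(v)=g^{i\bar j}\partial_{\bar j}(\bar Y^k\xi_{i,\bar k})-\xi_{i,\bar j}\big(\bar Y^kg_{j\bar i,\bar k}+\partial_{\bar i}\bar Y^j\big).$$
By (3.1), the first term integrates to $\int\bar\partial\xi[Y]\nu$. Since $Z_j=g_{j\bar k}\bar Y^k$, the last bracket is $(P+N)_{j\bar i}$. $\square$

**Lemma 3.2.** *Let $\mathcal F=\int(|\partial f|^2-|X|^2)\nu$ and $k=\int|T|^2\nu$. Then*
$$\dot{\mathcal F}=\int\big(|\nabla Z|^2+|E|^2+R[Y]\big)\nu,$$
$$\int\operatorname{tr}E\;\nu=\mathcal F-\tfrac12k,\qquad\frac d{dt}\int f\,\nu=-\mathcal F.$$

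*Proof.* Put $\mathcal I=\int|Z|^2\nu$ and $\mathcal J=\int X(Y)\nu=\int\dot\Psi\,\nu$. Then $\mathcal F=\mathcal I-2\mathcal J$.

The second identity follows from (3.1), (2.2) and $\operatorname{tr}N=\overline{\vartheta(Y)}$. The third follows from $\frac d{dt}\int f\nu=\int(\dot\Psi-\Delta f)\nu$ and (3.1).

For the first identity, apply the conjugate of (3.1) to the $(0,1)$-form $\langle\nabla_{\bar q}\xi,Z\rangle$:
$$\int\langle D\xi,Z\rangle\nu=\int\big(\bar\partial\xi[Y]-\langle\bar\partial\xi,P\rangle\big)\nu.\tag{3.4}$$
Lemma 3.1 with $\xi=Z$ gives
$$\dot{\mathcal I}=\operatorname{Re}\int\big(\dot Z(Y)-P[Y]+\langle E,P^*\rangle\big)\nu.$$
On the other hand, (2.3) and (3.4) give
$$\dot{\mathcal I}=\operatorname{Re}\int\big(2\dot Z(Y)-2P[Y]+|P|^2-|\nabla Z|^2-|N|^2-R[Y]\big)\nu.$$
Eliminating $\dot Z$, we get
$$\dot{\mathcal I}=\int\big(|\nabla Z|^2+|E|^2+R[Y]+|N|^2-|E-P^*|^2\big)\nu.$$
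Lemma 3.1 with $\xi=X$, together with Lemma 2.1 and (3.4), gives
$$\dot{\mathcal J}=\operatorname{Re}\int\langle U^*,N+E-P^*\rangle\nu.$$
The matrix $P-U=(f_{,i\bar j})$ is Hermitian, so $2U^*=N-(E-P^*)$. Hence $2\dot{\mathcal J}=\int(|N|^2-|E-P^*|^2)\nu$. Subtracting this from $\dot{\mathcal I}$ finishes the proof. $\square$

**Lemma 3.3.** *Every kernel satisfies $\tau\mathcal F\le C$. Moreover, for $0<\tau_0\le t_0$,*
$$\int_0^{\tau_0}\!\!\int\big(\tau^2|\nabla Z|^2+|\tau E-g|^2\big)\nu\,\frac{d\tau}\tau\le C(1+\tau_0)-\int f\,\nu\Big|_{\tau=\tau_0}.$$

*Proof.* Let $\mathcal W=\tau\mathcal F+\int f\nu-n\log\tau$. By Lemma 3.2,
$$\dot{\mathcal W}\ge\tau\int\big(|\nabla Z|^2+|E-g/\tau|^2\big)\nu-k,\tag{3.5}$$
and $\frac d{dt}(\tau^2\mathcal F-n\tau)=\tau\dot{\mathcal W}\ge-\tau k$.

For smooth positive data at $t_0$, integrating the last inequality gives $\tau\mathcal F\le n+\int k\,dt\le C$. Approximating $\delta_{x_0}$ gives the same bound for kernels.

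Choose coordinates centered at $x_0$ and unitary at $(x_0,t_0)$. Let $r$ be a smooth function equal to $|z|^2$ near $x_0$ and positive elsewhere. Jensen's inequality gives
$$\int f\nu\le\tau^{-1}\int r\,\nu+\log\int e^{-r/\tau}\sigma=n\log\tau-\Psi(x_0,t_0)+c_n+o(1)$$
as $\tau\to0$. Thus $\limsup_{\tau\to0}\mathcal W\le C$. Now integrate (3.5), using $\mathcal F\ge-a(0)^2$. $\square$

## 4. The main estimate

**Proposition 4.1.** *Assume the following.*

1. *$\int_0^{t_*}a(t)\,dt<\infty$.*
2. *For every kernel with $t_0$ sufficiently near $t_*$, there is $\tau_0\in[C^{-1},C]$, with $\tau_0\le t_0$, at which $\int f\nu\ge-C$.*

*Then $\operatorname{tr}_gh$ is bounded on $M\times[0,t_*)$. Here $t_*=\infty$ is allowed.*

*Proof.* Suppose not. Choose a sequence of points $(x_0,t_0)$ with $t_0\to t_*$ and
$$u_*:=u(x_0,t_0)=\max_{M\times[0,t_0]}u\longrightarrow\infty.$$
We suppress the index of the sequence; limits and $o(1)$ refer to it. Let $\nu$ be the kernel based at $(x_0,t_0)$, and let $L=\log(u_*\tau_0)\to\infty$. Define a probability average and its norm by
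$$\mathbb E[v]=\frac1L\int_{1/u_*}^{\tau_0}\!\int_Mv\,\nu\,\frac{d\tau}\tau,\qquad\|v\|=\mathbb E[|v|^2]^{1/2}.$$
For fixed $s<t_*$, put
$$V=\tau Y,\qquad q=\tau|Z|^2,\qquad\Sigma=\tau E-g,$$
$$e_s=\tau\operatorname{tr}_gg_s,\qquad e=e_0=\tau u.$$
Note that $|\bar\partial V|=\tau|\nabla Z|$ and $|V|_{g_s}^2\le qe_s$. Lemma 3.3 and (3.2) give
$$\int q\,\nu\le C\quad(\tau\le\tau_0),\qquad\|\bar\partial V\|+\|\Sigma\|+\|\sqrt\tau\,T\|+\|\tau\dot g\|\to0.\tag{4.1}$$
We shall also use the pointwise bounds
$$\tau|P|\le\sqrt n+|\Sigma|+\tau|\dot g|+\sqrt{q\tau}\,|T|,\qquad\sqrt\tau\,|\partial q|\le\sqrt q\,\big(\tau|P|+|\bar\partial V|\big).\tag{4.2}$$

**Step 1: late metrics have small energy.** Fix $t$ and let $m(s)=\int e_s\,\nu_t$. By (2.1) and (3.1),
$$|m'(s)|=\Big|2\operatorname{Re}\int X_s(V)\,\nu_t\Big|\le2a(s)\int\sqrt{qe_s}\,\nu_t\le Ca(s)\sqrt{m(s)}.$$
Since $m(t)=n\tau$, we get $\sqrt{m(s)}\le\sqrt{n\tau}+C\big|\int_s^ta\big|$. We have $\mathbb E[\tau]\to0$, and the probability of $\{t<s\}$ tends to zero. Therefore
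$$\int e\,\nu\le C\quad(\tau\le\tau_0),\qquad\limsup\mathbb E[e_s]\le CA_s^2,\tag{4.3}$$
where $A_s=\int_s^{t_*}a$. By assumption, $A_s\to0$ as $s\to t_*$.

**Step 2: the initial metric has definite energy.** By (2.7), $\Box\log u\le Cu$. Integrate this against $\nu$ over $0<\tau<\tau_0$. Using $u\le u_*$ for $\tau<1/u_*$, and (4.3) at $\tau_0$, we obtain $\log u_*\le C+CL\,\mathbb E[e]$. Thus
$$\liminf\mathbb E[e]>0.\tag{4.4}$$
The remaining steps contradict this.

**Step 3: cutoffs.** Let $w=\log(1+e)$. By (2.7),
$$\tau\Box w\le Ce-\frac{\tau^2|\Upsilon|^2}{(1+e)^2}.$$
Let $\varphi$ be convex, with $\varphi(0)=0$ and $0\le\varphi'\le1$. Integrating $\Box\varphi(w)$ and using (4.3) gives
$$\mathbb E\Big[\varphi'(w)\frac{\tau^2|\Upsilon|^2}{(1+e)^2}+\varphi''(w)\,\tau|\partial w|^2\Big]\le C.\tag{4.5}$$

Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For fixed $\Lambda,K\ge1$, set
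$$\zeta=\zeta(q)=\chi_0(q/\Lambda),\qquad\chi=\chi_0(w/K),\qquad\kappa=\zeta\chi.$$
Taking $\varphi''(w)=cK^{-1}\chi_0'(w/K)^2$ in (4.5) gives $\|\sqrt\tau\,\partial\chi\|^2\le C/K$. Direct differentiation gives $|\tau\dot e|\le e(1+\tau|\dot g|)$. Hence the operator $\mathcal V=\tau\partial_t-\bar V$ satisfies
$$\limsup\mathbb E\big[\zeta\,|\mathcal V\chi|^2\big]\le C\Lambda/K.\tag{4.6}$$

Next apply (3.1) to $(1-\zeta)Z$. By (4.1) and (4.2),
$$\mathbb E[(1-\zeta)q]\le C\,\mathbb E\big[1_{\{q\ge\Lambda\}}(\tau|P|+|\bar\partial V|)\big]\le C/\Lambda+o(1).$$
The probability of $\{w\ge K\}$ is at most $C/K$, so
$$\limsup\mathbb E[(1-\kappa)q]\le C/\Lambda+C\Lambda/K.\tag{4.7}$$

**Step 4: exact forms have no radial energy.** We claim that every fixed smooth $(1,0)$-form $\alpha$ on $M$ satisfies
$$\limsup\big|\operatorname{Re}\mathbb E\big[\kappa\,\bar\partial\alpha[V]\big]\big|\le C_\alpha\Lambda K^{-1/2}.\tag{4.8}$$

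Call a sequence of smooth time-dependent $(1,0)$-forms $\xi$ *admissible* if it is supported in $\{q\le2\Lambda\}$ and both $\sup\sqrt\tau|\xi|$ and $\|\tau\bar\partial\xi\|$ are bounded. These bounds may depend on $\Lambda$, $K$ and $\alpha$.

Lemma 3.1 and (3.1) give
$$\frac d{dt}\int\xi(V)\nu=\int\Big(\dot\xi(V)-\tau^{-1}\bar\partial\xi[V]+\operatorname{tr}(\bar\partial\xi\,\Sigma)\Big)\nu.$$
The left side also equals $\int(\partial_t-\bar Y)(\xi(V))\nu$. Comparing the two expressions,
$$\int\xi(\dot V)\nu=\int\Big(\xi(\bar\partial_{\bar Y}V)+\operatorname{tr}(\bar\partial\xi\,\Sigma)\Big)\nu.$$
Integrate these two identities in time and divide by $L$. For admissible $\xi$ the boundary terms are bounded, so (4.1) yields
$$\mathbb E\big[\bar\partial\xi[V]-\tau\dot\xi(V)\big]\to0,\qquad\mathbb E[\tau\xi(\dot V)]\to0.\tag{4.9}$$

We check that
$$\xi_1=\kappa\alpha\qquad\text{and}\qquad\xi_2=\big(\operatorname{Re}\alpha(V)\big)\,\chi\,\zeta'(q)\,Z$$
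are admissible. On their supports $q$ and $e$ are bounded, and
$$\sqrt\tau|\alpha|\le C_\alpha\sqrt e,\qquad\tau|\bar\partial\alpha|\le C_\alpha e,\qquad\tau|\nabla\alpha|\le C_\alpha(e+\tau|\Upsilon|).$$
The product rule now gives the required bounds, using (4.1), (4.2), the bound on $\partial\chi$, and (4.5) with $\varphi(w)=w$.

The first limit in (4.9), applied to $\xi_1$, says that
$$\mathbb E\big[\kappa\,\bar\partial\alpha[V]\big]=\mathbb E\big[\alpha(V)\,\zeta\,\mathcal V\chi\big]+\mathbb E\big[\alpha(V)\,\chi\,\zeta'(q)\,\mathcal Vq\big]+o(1).\tag{4.10}$$
Since $|\alpha(V)|\le C_\alpha\sqrt{qe}$, the first term on the right has modulus at most $C_\alpha\Lambda K^{-1/2}+o(1)$, by (4.3) and (4.6).

For the second term, differentiate $q=|V|^2/\tau=Z(V)$:
$$\tau\dot q=q+\dot g[V]+2\operatorname{Re}\tau Z(\dot V),\qquad\bar V(q)=P[V]+Z(\bar\partial_{\bar V}V).$$
The antisymmetry of $T$ gives $N[V]=0$. Hence $P[V]=q+\dot g[V]+\tau^{-1}\Sigma[V]$, and
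$$\big|\mathcal Vq-2\operatorname{Re}\tau Z(\dot V)\big|\le q\big(|\Sigma|+|\bar\partial V|\big).$$
The real part of the second term in (4.10) is therefore $2\operatorname{Re}\mathbb E[\tau\xi_2(\dot V)]+o(1)$. This tends to zero by (4.9), which proves (4.8).

**Step 5: conclusion.** Put $\alpha_s=\int_0^sX_r\,dr$, so that
$$h=g_s-\bar\partial\alpha_s-(\bar\partial\alpha_s)^*.\tag{4.11}$$
Evaluate (4.11) on $V$. By (4.3) and (4.8),
$$\limsup\mathbb E\big[\kappa|V|_h^2\big]\le C\Lambda A_s^2+C_s\Lambda K^{-1/2}.$$
Using $|V|_h\le\sqrt{qe}$, (4.7) and Cauchy–Schwarz, we deduce
$$\limsup\big(\mathbb E|V|_h\big)^2\le C\Lambda A_s^2+C_s\Lambda K^{-1/2}+C/\Lambda.$$
Let $K\to\infty$, then $s\to t_*$, and then $\Lambda\to\infty$. This gives $\mathbb E|V|_h\to0$.

Finally, take the trace of (4.11) and use (3.1):
$$\mathbb E[e]=\mathbb E[e_s]-2\operatorname{Re}\mathbb E[\alpha_s(V)].$$
For fixed $s$, the last term tends to zero. Thus $\limsup\mathbb E[e]\le CA_s^2$ for every $s<t_*$, contradicting (4.4). $\square$

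## 5. Regularity and long-time existence

For $R=0$ the next lemma is contained in [S1]. We adapt the idea of that proof to allow twisting.

**Lemma 5.1.** *If $\operatorname{tr}_gh$ is bounded on $M\times[0,t_*)$, then $g$ and $g^{-1}$ are bounded there in every $C^k$ norm.*

*Proof.* By (2.6), $g$ is uniformly equivalent to $h$. In coordinates, (2.1) reads
$$\dot g=g^{p\bar q}g_{,p\bar q}+(\text{terms quadratic in first derivatives})+R.$$
By parabolic $L^p$ and Schauder estimates, it suffices to bound the first spatial derivatives of $g$.

Suppose they are unbounded, and rescale the coordinates parabolically at their running maxima. The same estimates, applied also to $\dot\beta=D\beta$, give a smooth limit $(g,\beta)$ on $\mathbb C^n\times(-\infty,0]$. In this limit $R=0$, the tensors $g,g^{-1},\beta$ are bounded, and $g$ is not constant.

For a constant vector $v$ and a constant covector $\eta$, put $\xi_p=\eta_p+v^i\beta_{ip}$ and
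$$G[v,\eta]=|v|^2+|\xi|^2.$$
This is a bounded Hermitian form on $\mathbb C^{2n}$ with determinant one. We have
$$\Box|v|^2=-|\nabla v|^2+Q[v],\qquad|\bar\partial\xi|^2=Q[v],$$
$$(\dot\xi-D\xi)_p=-(\nabla_qv^i)T_{ip\bar q}.$$
By (2.3), $\Box G[v,\eta]\le-(|\nabla v|-|N_\xi|)^2\le0$.

Apply the Krylov–Safonov weak Harnack inequality to $\sup G[v,\eta]-G[v,\eta]$, a nonnegative supersolution with infimum zero. It follows that $G[v,\eta]$ tends to its supremum in normalized measure on $B_r\times(-3r^2,-2r^2)$ as $r\to\infty$.

By polarization, $G$ tends in measure to a constant Hermitian form $G_\infty$, and $G\le G_\infty$ everywhere. Both forms have determinant one, so $G\equiv G_\infty$. Hence $g$ is constant, a contradiction. $\square$

**Corollary 5.2.** *We have $t_*=\infty$.*

*Proof.* Suppose $t_*<\infty$. The first hypothesis of Proposition 4.1 holds by (2.6).

For the second, take $\tau_0=t_0$. Lemma 3.3 bounds $\sqrt{\nu_0/\sigma_0}$ in $W^{1,2}(M,h)$. The Sobolev and Jensen inequalities then give $\int f\nu_0\ge-C$.

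Proposition 4.1 and Lemma 5.1 now extend the flow past $t_*$, a contradiction. $\square$

## 6. Convergence

We verify the hypotheses of Proposition 4.1 for $t_*=\infty$.

Taking $\nu=\sigma$ in (3.1) and using $\dot\sigma=(\operatorname{tr}U)\sigma$ gives
$$\frac d{dt}\int v\,\sigma=\int\big(\Box v+|X|^2v\big)\sigma.\tag{6.1}$$
The choices $v=1$, $v=|\beta|^2$ and $v=|X|^2$ show that
$$\delta(t):=\int_t^\infty\!\!\int(|X|^2+|T|^2)\sigma\longrightarrow0,\qquad\int_t^\infty\!\!\int(|\nabla X|^2+|U|^2)\sigma\le Ca(t)^2.\tag{6.2}$$

### Mixed volumes

**Lemma 6.1.** *The numbers $m_p=\int\omega_t^p\wedge\omega_0^{n-p}$ are bounded independently of $t$.*

*Proof.* Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $g$ relative to $h$, and let $d_p=\lambda_1\cdots\lambda_p$. Then $m_p$ is comparable to $\int d_p\,\mu$.

Expand the constant $\int F_t^p\wedge F_0^{n-p}$ according to the type of $F_t^p$. The $(p,p)$-part contributes at least $m_p$. Indeed, each of its other terms is a positive multiple of $\omega_t^i\wedge\omega_0^j\wedge\gamma\wedge\bar\gamma$ with $\gamma$ of type $(2l,0)$, and so is nonnegative.

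For $j\ge1$, the bound on $|\beta|$ shows that the parts of type $(p\pm j,p\mp j)$ have $h$-norm at most
$$C\sqrt{d_{p+j}d_{p-j}}\le C\sqrt{d_{p+1}d_{p-1}}.$$
Thus $m_p\le C+C\sqrt{m_{p-1}m_{p+1}}$ for $0<p<n$.

It follows that $p\mapsto\log(1+m_p)+C'p^2$ is convex for some uniform $C'$. Its values at $p=0$ and $p=n$ are bounded by (2.6). $\square$

### Mixing

Let $\bar\sigma=\sigma/\int\sigma$. Write the kernel based at $(x,s+\tau)$, evaluated at time $s$, as $\nu=\rho_x\bar\sigma_s$.

**Lemma 6.2.** *Let $\varepsilon>0$. If $\tau$ is sufficiently large and $s\ge\tau$, then for every $x$,*
$$\int|\rho_x-1|\,\bar\sigma_s\le\varepsilon,\qquad\int(\log\rho_x)^2\,\nu\le C.$$

*Proof.* Let $v$ be a real solution of $\Box v=0$ on $[s,s+\tau]$. Then $\Box v^2=-2|\partial v|^2$, and $\Box|\partial v|^2\le0$ by (2.4). As in [HN], these facts give
$$2\tau|\partial v|^2(x,s+\tau)\le\operatorname{Var}_\nu(v_s)\le2\tau\int|\partial v_s|^2\nu.\tag{6.3}$$

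By Lemma 3.3 and (3.3), $\int|\partial\log\rho_x|^2\nu\le C/\tau$. Put $c(x)=\int\sqrt{\rho_x}\,\bar\sigma_s\le1$. Using (6.3), the bound on $m_1$, and the $L^1$ Poincaré inequality of $h$, we obtain
$$\operatorname{Var}_\nu(\log\rho_x)\le C,\qquad\int|\sqrt{\rho_x}-c(x)|\,\bar\sigma_s\le C\tau^{-1/2}.$$

Suppose that $c(x)\ge\frac12$. For large $\tau$, the set $\{|\sqrt{\rho_x}-c(x)|\le\frac14\}$ has $\nu$-measure at least $\frac1{32}$, and $\log\rho_x$ is bounded on it. The variance bound therefore gives $\int(\log\rho_x)^2\nu\le C$. Splitting the integral $1=\int\rho_x\bar\sigma_s$ at the level $\rho_x=\sqrt\tau$ yields
$$1\le c(x)^2+C\tau^{-1/4}+C(\log\tau)^{-2}.$$
So whenever $c(x)\ge\frac12$, the number $c(x)$ is in fact close to $1$.

The function $c$ is continuous, $M$ is connected, and $\int|\rho_x-1|\bar\sigma_s\le2\sqrt{1-c(x)^2}$. It therefore suffices to find one point with $c(x)\ge\frac12$.

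Apply the first inequality of (6.3) to all $v_s$ with $|v_s|\le1$. By duality,
$$\int|d_x\rho_x|_h\,\bar\sigma_s\le C\tau^{-1/2}(\operatorname{tr}_hg_{s+\tau})^{1/2}(x).$$
Let $\bar\rho=\int\rho_x\,\bar\sigma_{s+\tau}(x)$. The Poincaré inequality in $x$ and the bound on $m_1$ give a point $x$ with $\int|\rho_x-\bar\rho|\bar\sigma_s\le C\tau^{-1/2}$.

Applying (6.1) to the same solutions $v$ gives $\int|\bar\rho-1|\bar\sigma_s\le C\delta(s)$. At this point $x$, therefore, $c(x)\ge\int\min(\rho_x,1)\bar\sigma_s\ge\frac12$ for large $\tau$. $\square$

### A div–curl estimate

Let $\mathcal H$ be the space of $(1,0)$-forms that are harmonic for the $\partial$-Laplacian of $h$. Give it the $L^2(h)$ norm, and let $\Pi$ be the orthogonal projection onto it. The bound on $m_1$ gives
$$\|\Pi\xi\|_{\mathcal H}\le C\int|\xi|_h\,\mu\le C\Big(\int|\xi|^2\sigma\Big)^{1/2}.\tag{6.4}$$

The next proof uses Lipschitz truncation, as in the div–curl lemma of [CDM].

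**Lemma 6.3.** *For each $\varepsilon>0$ there is $\theta>0$, independent of time, with the following property. If $|\xi|\le1$, $\Pi\xi=0$ and*
$$\int\big(|\nabla\xi|^2+|\bar\partial\xi|^2+|T|^2+|X|^2\big)\sigma\le\theta,$$
*then $\int|\xi|^2\sigma\le\varepsilon$.*

*Proof.* Put $W=\xi^\sharp$. The bounds on $m_1$, $m_{n-1}$ and $m_2$ give, respectively,
$$\|\xi\|_{L^2(h)}\le C,\qquad\|W\|_{L^2(h)}\le C,\qquad\|\partial\xi\|_{L^1(h)}\le C\sqrt\theta.$$
The function $\operatorname{div}_\sigma W=\overline{\operatorname{tr}\bar\partial\xi}-\langle X,\xi\rangle$ also has $L^1$ norm at most $C\sqrt\theta$.

The Hodge decomposition for $h$ gives $\xi=\partial v+r$ with $\|v\|_{W^{1,2}(h)}\le C$. The form $r$ is the image of $\partial\xi$ under a fixed operator of order $-1$, so $\|r\|_{L^1(h)}\le C\sqrt\theta$.

Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|v|+|dv|_h+|W|_h$ on $(M,h)$. It is bounded in $L^2$. So for any integer $l\ge1$, there is $\lambda\in\{2,4,\dots,2^l\}$ such that $B=\{\mathcal M>\lambda\}$ satisfies $\lambda^2\mu(B)\le C/l$.

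By Lipschitz truncation, there is a function $v_\lambda$ that equals $v$ outside $B$ and satisfies $|v_\lambda|+|dv_\lambda|_h\le C\lambda$. Almost everywhere outside $B$ we have $|\xi|^2=(\partial v_\lambda+r)(W)$ and $|W|_h\le\lambda$. Hence
$$\begin{aligned}\int|\xi|^2\sigma&\le\sigma(B)+\Big|\int v_\lambda\operatorname{div}_\sigma W\,\sigma\Big|+C\lambda\int_B|W|_h\,\sigma+C\lambda\|r\|_{L^1(h)}\\&\le Cl^{-1/2}+C2^l\sqrt\theta.\end{aligned}$$
Choose $l$ large and then $\theta$ small. $\square$

### Exponential decay

**Lemma 6.4.** *The function $a(t)$ decays exponentially.*

*Proof.* For $\eta\in\mathcal H$, solve $\Box v=\operatorname{tr}_g\bar\partial\eta$ with $v_0=0$, and put $\eta_t=\eta+\partial v_t$. Then $\dot\eta_t=\mathcal L\eta_t$ and $\Pi\eta_t=\eta$. By (2.4), (6.1) and (6.2),
$$\sup_{M\times[0,\infty)}|\eta_t|^2+\int_0^\infty\!\!\int\big(|\nabla\eta_t|^2+|\bar\partial\eta_t|^2\big)\sigma\le C\|\eta\|_{\mathcal H}^2.\tag{6.5}$$

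Fix a small $\varepsilon>0$, then take $\tau$ large and $t\ge\tau$. We may assume $a(t)>0$. Let $(\eta^j)$ be an orthonormal basis of $\mathcal H$. By (6.2) and (6.5), there is a time $s\in[t,t+\tau]$ at which
$$\int\Big(\frac{|\nabla X|^2+|U|^2}{a(t)^2}+|T|^2+|X|^2+\sum_j\big(|\nabla\eta_s^j|^2+|\bar\partial\eta_s^j|^2\big)\Big)\sigma\le\frac C\tau.$$

Set $\eta=\Pi X_s$, and $\xi_r=X_r-\eta_r$ for $r\ge s$. By (6.4) and (6.5), $|\xi_r|\le Ca(t)$. Since $\Pi\xi_s=0$, Lemma 6.3 gives
$$\int|\xi_s|^2\sigma\le\varepsilon a(t)^2$$
when $\tau$ is large.

By (2.4), $\Box|\xi|^2\le2|\dot g||T||\xi|$. Thus (6.1) and (6.2) give, for all $r\ge s$,
$$\int|\xi_r|^2\sigma\le\big(\varepsilon+C\sqrt{\delta(t)}\big)a(t)^2\le2\varepsilon a(t)^2.$$
Now let $r\to\infty$. We have $\eta=\Pi X_r-\Pi\xi_r$ and $a(r)\to0$, so (6.4) gives $\|\eta\|_{\mathcal H}^2\le C\varepsilon a(t)^2$.

Since $X_s=\xi_s+\eta_s$, it follows that $\int|X_s|^2\sigma\le C\varepsilon a(t)^2$. By (2.5) and Lemma 6.2,
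$$a(t+2\tau)^2\le\sup_x\int|X_s|^2\rho_x\,\bar\sigma_s\le C\varepsilon a(t)^2.$$
The constant $C$ is independent of $\varepsilon$ and $\tau$. Choose $\varepsilon$ with $C\varepsilon\le\frac14$. $\square$

**Proof of Theorem A.** Lemmas 6.4 and 6.2 give the two hypotheses of Proposition 4.1. By Lemma 5.1, $g$ and $g^{-1}$ are then bounded in every $C^k$, uniformly in time.

By interpolation, $X\to0$ exponentially in every $C^k$. So by (2.1), $\omega_t$ converges exponentially to a metric $\omega_\infty$ in the Aeppli class of $\omega_0$, and $X=0$ for this metric.

Lemma 2.1 gives $\Delta\Psi+\frac12|T|^2=0$ in the limit. By the strong maximum principle, $\Psi$ is constant and $T=0$. $\square$

## 7. Generalized Kähler manifolds

**Proposition 7.1.** *If a GK structure $(g,b,I,J)$ on $M$ has holomorphically trivial canonical bundles, then the canonical bundle of $(M,I)$ is holomorphically trivial and $\omega_I$ is Hermitian-symplectic.*

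*Proof.* Apply a $b$-field transformation so that $b=0$, and write the twisted differential as $d_H=d+H\wedge$. Consider the involutive isotropic bundles
$$\ell_+=\{v+gv:v\in T_I^{0,1}\},\qquad\ell_-=\{v-gv:v\in T_J^{0,1}\}.$$
After relabelling and conjugating the spinors, $\psi_1$ has annihilator $\ell_+\oplus\ell_-$ and $\psi_2$ has annihilator $\ell_+\oplus\bar\ell_-$.

Write $\omega=\omega_I$. The bundle of forms annihilated by $\ell_+$ is
$$\mathcal E=e^{-\sqrt{-1}\omega}\wedge\Lambda_I^{\bullet,0}.$$
Involutivity of $\ell_+$ gives $H=\sqrt{-1}(\bar\partial-\partial)\omega$. So a section $\varphi=e^{-\sqrt{-1}\omega}\wedge\gamma$ is $d_H$-closed exactly when
$$d\gamma=2\sqrt{-1}\,\partial\omega\wedge\gamma.\tag{7.1}$$

The bundle $\mathcal E$ is the spinor module of
$$\ell_-\oplus\bar\ell_-\cong\ell_+^\perp/\ell_+\cong T_I^{1,0}\oplus\Lambda_I^{1,0}.$$
Its Mukai pairing is $B(\varphi,\varphi')=[\gamma^\top\wedge\gamma']_{n,0}$, where $\top$ reverses the order of factors.

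This pairing is invariant under the spin action of $(2,0)$-forms. By (7.1), it is therefore holomorphic on closed sections. The pure spinors $\psi_1,\psi_2\in\mathcal E$ have transverse annihilators $\ell_-$ and $\bar\ell_-$. Hence $\Theta=B(\psi_1,\psi_2)$ is a nowhere vanishing holomorphic $n$-form on $(M,I)$. By symmetry, $(M,J)$ also has trivial canonical bundle.

Identify $\bar\ell_-\cong\ell_-^*\cong\Lambda_J^{0,1}$, and decompose
$$\mathcal E=\bigoplus_j\mathcal E^j,\qquad\mathcal E^j=\Lambda_J^{0,j}\cdot\psi_1.$$
Since $\psi_1$ is closed, the degree-raising part of $d_H$ corresponds to the Lie algebroid differential of its annihilator [G1]. Restricting to $\ell_-$, the component $\mathsf d:\mathcal E^j\to\mathcal E^{j+1}$ of $d_H$ corresponds to $\bar\partial_J$.

We use two facts from Gualtieri's Hodge theory [G2], in which the $\mathcal E^j$ form one edge of the Hodge diamond:

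- The Laplacians satisfy $\Delta_{d_H}=4\Delta_{\mathsf d}$.
- The adjoint of $d_H$ is $*d_H*^{-1}$, where $*$ is Clifford multiplication by the volume element of the graph of $g$.

By the first fact, $\Delta_{d_H}$ preserves each $\mathcal E^j$, and the harmonic sections of $\mathcal E^j$ represent $H^{0,j}(M,J)$ bijectively. By the second, closed sections of $\mathcal E$ are harmonic, because $*$ acts on $\mathcal E$ as a constant.

Now $\Theta=e^{-\sqrt{-1}\omega}\wedge\Theta$ is a nonzero closed section of $\mathcal E$. Write $\Theta=\sum c_j\cdot\psi_1$, and choose $j$ with $c_j\ne0$. Then $[c_j]\ne0$ in $H^{0,j}(M,J)$. By Serre duality on $(M,J)$, there is a harmonic section $\varphi=c'\cdot\psi_1$ of $\mathcal E^{n-j}$ with $c'\wedge c_j\not\equiv0$.

The functional $B(\psi_1,\cdot)$ vanishes on $\mathcal E^i$ for $i<n$ and is injective on $\mathcal E^n$. Hence
$$B(\varphi,\Theta)=\pm B\big(\psi_1,(c'\wedge c_j)\cdot\psi_1\big)\not\equiv0.$$
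On the other hand, writing $\varphi=e^{-\sqrt{-1}\omega}\wedge\sum\gamma_p$ with $\gamma_p$ of type $(p,0)$, we have $B(\varphi,\Theta)=\gamma_0\Theta$. By (7.1), $\gamma_0$ is constant, so we may normalize $\gamma_0=1$.

Then (7.1) gives $d\gamma_2=2\sqrt{-1}\,\partial\omega$. Thus $\omega-\operatorname{Im}\gamma_2$ is a closed real form with $(1,1)$-part $\omega$. $\square$

We recall the following results of [ST2, GS, AFSU]. They are stated in the gauge fixing $I$ and in our time normalization. Define $\phi_i$ by $(\psi_i,\bar\psi_i)=e^{-\phi_i}dV_g$, so that $\Phi=\phi_1-\phi_2$.

1. The generalized Kähler–Ricci flow is the pluriclosed flow of $\omega_I$, together with equations for $b$ and $J$. The derivatives $\dot b$ and $\dot J$ are linear in the Bismut Ricci form $\rho_I$, with coefficients determined by $I$ and the fixed Poisson tensor.
2. One has $\rho_I=-\frac12dJd\Phi$. The flow is the deformation within the GK class generated by a constant multiple of $\Phi_t$.
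3. Along the flow, the defining spinors can be chosen closed and in fixed twisted cohomology classes, with $\Box\phi_i=\frac12|T|^2$.
4. A compact generalized Calabi–Yau structure is Kähler Ricci-flat for both $I$ and $J$, and is unique in its GK class.

**Proof of Theorem B.** By Proposition 7.1, Theorem A applies with $\mu$ a multiple of $\Theta\wedge\bar\Theta$. So the flow exists for all time and $g_t$ converges exponentially.

The form $\rho_I$ is a constant multiple of $d\operatorname{Im}X$, so it decays exponentially in $C^\infty$. By (1), $b_t$ and $J_t$ converge exponentially, and the limit is a GK structure.

Since $\Box\Phi=0$ and the metrics converge smoothly, $\Phi_t$ converges exponentially in $C^\infty$ to a constant $\Phi_\infty$. Reparametrize by $t=r/(1-r)$. The path and its generating functions $(\Phi_t-\Phi_\infty)\,dt/dr$ then extend smoothly to $r=1$. By (2), the limit lies in the initial GK class.

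Each $\psi_i^t$ is closed and of pure type, so it is the harmonic representative of its fixed class [G2]. It therefore converges smoothly. The limit is nowhere zero, because $\phi_i-\Psi$ solves the heat equation and so $\phi_i$ is bounded.

The limiting structure thus has closed defining spinors and constant $\Phi$. Uniqueness is (4). $\square$

**Proof of Corollary C.** By [ASU, §2.2 and Theorem 1.2], the volume form $\mathrm{vol}=e^{-\phi_2}dV_g$ is adapted. Its Goto scalar curvature is $\frac14\mathcal R$, where, in Riemannian notation,
$$\mathcal R=\mathrm{Scal}_g-\tfrac1{12}|H|^2+2\Delta_g\phi_2-|d\phi_2|^2.$$
Run the flow from any structure in the class. Since $\Box\phi_2=\frac12|T|^2$, it is known [S3] (see also [S4, §2.2]) that $\inf_M\mathcal R$ is nondecreasing and that
$$\frac d{dt}\int v\,\mathrm{vol}=\int\big(\Box v-\tfrac12\mathcal Rv\big)\mathrm{vol}.$$
The total mass of $\mathrm{vol}$ is cohomological, so $\int\mathcal R\,\mathrm{vol}=0$ at all times.

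For the generalized Calabi–Yau structure, this identity reads $\int|d\phi_2|^2\mathrm{vol}=0$. Hence $\mathcal R=0$, which proves existence.

Conversely, suppose that $\mathcal R$ is initially constant. Then it vanishes initially, and remains nonnegative with integral zero. So $\mathcal R\equiv0$, and the normalization $\nu$ of $\mathrm{vol}$ is a conjugate heat solution.

For this solution, $f=\phi_2-\Psi+\text{const}$ solves the heat equation, so $\int f\nu$ is constant. Lemma 3.2 gives, in turn, $\mathcal F=0$, then $\nabla Z=0$ and $E=0$, and finally $T=0$.

These equations say that $g$ is a compact steady gradient Kähler–Ricci soliton, so it is Ricci-flat. By (2), $dJd\Phi=0$, and hence $\Phi$ is constant. Uniqueness now follows from (4). $\square$
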